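\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Rigidity of partial entropy and the Kaplan--Yorke formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

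\begin{abstract}
We prove a dichotomy for the Ledrappier--Young partial entropies of $C^\infty$
diffeomorphisms in arbitrary dimension. For every ergodic hyperbolic measure with
simple positive exponents, either all partial entropies are determined by the
entropy and the exponents through the Kaplan--Yorke formula, or a strong unstable
lamination carrying entropy is jointly integrable, along the measure, with a slower
direction. No domination, bunching, product structure or absolute continuity is
assumed. Applications include the continuity of partial entropy, the Kaplan--Yorke
dimension formula for non-integrable SRB measures, and the rigidity of Gibbs
$u$-states.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu$ be an ergodic measure of a smooth diffeomorphism $f$, with distinct
positive Lyapunov exponents $\lambda_1>\dots>\lambda_u$ of multiplicities
$m_1,\dots,m_u$. Ledrappier and Young \cite{LY1,LY2} attached to the $k$ largest
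exponents a strong unstable lamination $W^k$ and a partial entropy
$h^k=h^k_\mu(f)$. They proved that
\begin{equation}\label{LY}
h^k-h^{k-1}=\gamma_k\lambda_k,\qquad 0\le\gamma_k\le m_k,\qquad
h^0=0,\qquad h^u=h_\mu(f).
\end{equation}
The transverse dimensions $\gamma_k$ add up to the dimension of $\mu$ along
unstable manifolds. The formula does not say how the entropy is shared among the
directions. It gives only the bound
\begin{equation}\label{KY}
h^k\ \ge\ \max\Big\{0,\ h_\mu(f)-\sum_{j>k}m_j\lambda_j\Big\}.
\end{equation}

It was shown recently in \cite{CP} that $h^k$ is upper semi-continuous when the
corresponding sum of exponents converges. To pass from semi-continuity to
continuity, or to compute a dimension, one needs the value of $h^k$. We say that
$\mu$ satisfies the \emph{Kaplan--Yorke formula} if \eqref{KY} is an equality for
every $k$, that is, if the entropy fills the weak directions before it enters the
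strong ones. For an SRB measure and the inverse map, this gives the dimension
formula conjectured for typical systems in \cite{FKYY}.

The formula can fail. Take a product of two hyperbolic automorphisms of $\mathbb T^2$
with exponents $\lambda_1>\lambda_2$, with volume on the first factor and a mixing
measure of small entropy on the second. In this example the invariant laminations
are jointly integrable. This suggests the question
\[
\text{\it Non-integrability}\quad\stackrel{?}{\Longrightarrow}\quad
\text{\it Kaplan--Yorke formula.}
\]
We answer it positively, in every dimension and for individual measures. The
relevant notion of integrability is given in Definition \ref{def}.

\begin{theorem}\label{main}
Let $f$ be a $C^\infty$ diffeomorphism of a closed manifold, and let $\mu$ be an
ergodic hyperbolic measure whose positive exponents are simple. Then either
\[
h^k_\mu(f)=\max\{0,\ h_\mu(f)-\lambda_{k+1}-\dots-\lambda_u\}
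\qquad\text{for all }1\le k\le u,
\]
or there is $k\in\{2,\dots,u\}$ such that $h^{k-1}_\mu(f)>0$ and $\mu$ is
integrable at level $k$.
\end{theorem}

\subsection{Main results}

From now on, $f$ is a $C^\infty$ diffeomorphism of a closed manifold $M$ and $\mu$
is ergodic. Let $E_k$ be the Oseledets bundle of $\lambda_k$, and let
$F_k=E_1\oplus\dots\oplus E_k$ be the tangent bundle of $W^k$.

Fix a measurable partition $\xi$ subordinate to $W^u$, as in \cite{LS}. Thus,
almost surely, $\xi(x)$ is a bounded neighborhood of $x$ in $W^u(x)$ and
$f^{-1}(\xi(fx))\subset\xi(x)$. Put
\[
\xi^k(x)=\xi(x)\cap W^k(x),\qquad \xi^k_t=f^{-t}\xi^k,\qquad \xi_t=f^{-t}\xi .
\]
Let $\mu^k_x$ be the conditional measure on $\xi^k(x)$. The partition $\xi^k$ is
increasing and subordinate to $W^k$, so $H(\xi_t\mid\xi^k)=th^k$. When $\mu$ is
hyperbolic, fix also a partition $\eta$ subordinate to $W^s$, with the same
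properties for $f^{-1}$. Our results hold for every choice of $\xi$ and $\eta$.

\begin{definition}[Integrability along a Measure]\label{def}\leavevmode
\begin{enumerate}
\item Let $2\le k<u$. Inside $W^{k+1}(x)$, the leaves of $W^{k-1}$ are the fibers
of a smooth submersion (Section \ref{nf}). This identifies the spaces
$F_{k+1}/F_{k-1}$ at all points of a leaf. We call $\mu$ \emph{integrable at level
$k$} if, under this identification,
\[
E_{k+1}(y)=E_{k+1}(x)\pmod{F_{k-1}}
\]
for $\mu$-a.e.\ $x$ and $\mu_x^{k-1}$-a.e.\ $y$.
\item Let $\mu$ be hyperbolic and $u\ge2$. Choose $x$ with law $\mu$, and $t$
uniformly in $\{n,\dots,2n\}$. Then choose $y\in\xi^{u-1}_t(x)$ and
$x'\in(f^n\eta)(x)$ independently, according to the conditional measures. We call
$\mu$ \emph{integrable at level $u$} if, for every $K>0$,
\[
\mathbb P\Big(\dist\big(W^s_\loc(y),\,W^{u-1}_\loc(x')\big)>2^{-Kn}\Big)
\xrightarrow[n\to\infty]{}0 .
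\]
\end{enumerate}
We call $\mu$ \emph{non-integrable} if there is no level $k$ with $h^{k-1}>0$ at
which it is integrable.
\end{definition}

In (2), the points $y$ and $x'$ are exponentially close to $x$. The condition says
that typical quadrilaterals formed by stable and strong unstable leaves close up
to infinite order.

\subsubsection{The weakest expanding direction}

\begin{theorem}\label{top}
Let $\mu$ be hyperbolic, with $u\ge2$ and $m_u=1$. Then either $\gamma_u=1$ or
$\mu$ is integrable at level $u$.
\end{theorem}

\subsubsection{The intermediate directions}

The next theorem allows zero exponents.

\begin{theorem}\label{mid}
Let $2\le k<u$, with $m_k=m_{k+1}=1$ and $\gamma_{k+1}>0$. Then either
$\gamma_k=1$ or $\mu$ is integrable at level $k$.
\end{theorem}

\begin{remark}[Comparison with Earlier Work]
The Kaplan--Yorke formula was proved by Ledrappier and Young for random
diffeomorphisms with non-degenerate noise \cite{LY3}. For individual systems,
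Hochman's inverse theorem \cite{Ho} led to the corresponding formula for
self-affine measures: see \cite{BHR,HR} for the plane, \cite{Ra} for $\R^3$ and
\cite{LPZ} for $\R^d$. These works concern affine maps and Bernoulli measures.

A second line of work uses the method of Eskin and Mirzakhani \cite{EM} to derive
the SRB property from non-integrability \cite{BRH,Ka,ALOS,EPZ,BEFR}. Integrability
to high order appears as the obstruction in \cite{EPZ}. There the measure is
stationary, or is absolutely continuous along a family of unstable submanifolds.
In Theorem \ref{top} this assumption is replaced by positive entropy along
$W^{u-1}$. We do not treat multiple exponents at the level under consideration,
nor zero exponents in Theorem \ref{top}.
\end{remark}

\subsection{Applications and examples}

The proofs of the following statements are in Section \ref{app}.

\subsubsection{Continuity of partial entropy}

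At non-integrable measures, the semi-continuity of \cite{CP} becomes continuity.

\begin{corollary}\label{cont}
Let $(f,\mu)$ be as in Theorem \ref{main}, with $\mu$ non-integrable. Let $\mu_n$
be an ergodic measure of a $C^{1+\alpha}$ diffeomorphism $f_n$. Assume that
\begin{itemize}
\item $f_n\to f$ in $C^1$, the $C^{1+\alpha}$ norms of $f_n^{\pm1}$ are bounded,
and $\mu_n\to\mu$;
\item the entropy and the Lyapunov exponents of $\mu_n$ converge to those of $\mu$.
\end{itemize}
Then $h^k_{\mu_n}(f_n)\to h^k_\mu(f)$ for every $1\le k\le u$.
\end{corollary}

\subsubsection{SRB measures and Gibbs $u$-states}

\begin{corollary}\label{srb}
Let $\mu$ be an ergodic hyperbolic SRB measure of $f$ whose negative exponents are
simple, and which is non-integrable for $f^{-1}$. List all exponents with
multiplicity as $\chi_1\ge\chi_2\ge\cdots$, and let $j$ be maximal with
$\chi_1+\dots+\chi_j\ge0$. Then
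\[
\dim_H\mu=j+\frac{\chi_1+\dots+\chi_j}{|\chi_{j+1}|},
\]
where the fraction is omitted if $j=\dim M$.
\end{corollary}

We also obtain a version of the rigidity theorems of \cite{Ka,EPZ,BEFR}.

\begin{corollary}\label{gibbs}
In the setting of Theorem \ref{top}, suppose that $\mu$ is absolutely continuous
along $W^{u-1}$. Then $\mu$ is an SRB measure or is integrable at level $u$.
\end{corollary}

\subsubsection{Horseshoes}

In Section \ref{ex} we check the hypothesis on explicit horseshoes of arbitrary
unstable dimension. All their ergodic measures are non-integrable.

\bigskip
\noindent{\bf Strategy of proof}
\smallskip

Suppose that $\gamma_k<1$. We couple a typical point $x$ with a typical point $z$
on another leaf of $W^k$, so that their orbits stay exponentially close for a time
of order $n$.
\begin{enumerate}
\item The coupling is chosen so that the leaf of $z$ carries only $o(n)$
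information about the position of $x$ in its own leaf. This weak product
structure, in the spirit of \cite{BPS}, is available for every measure.
\item The transverse coordinates of $z$ and $x$ differ by a term which, on each
window of scales, is almost independent of the coordinate of $x$. Hochman's
theorem forces this term to have entropy $o(n)$ along $W^{k-1}$. The comparison of
nearby projections is inspired by \cite{Wu}, and the use of the slow direction in
Theorem \ref{mid} by \cite{HR}.
\item Normal forms on a jet bundle place this term, up to a very small error, in a
fixed finite-dimensional space of functions. There, zero entropy forces it to be
almost constant.
\end{enumerate}

\bigskip
\noindent{\bf Organization of the paper}
\smallskip

Section \ref{pesin} introduces transverse coordinates and studies their entropy.
Section \ref{rig} proves Theorems \ref{main}, \ref{top} and \ref{mid}. Section
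\ref{app} contains the applications, and the appendix proves the H\"older
estimates.

\section{Pesin theory and transverse measures}\label{pesin}

\subsection{Conventions}

Logarithms are to base $2$, and $M$ is embedded in a Euclidean space. Our random
objects depend on an integer $n\to\infty$. \emph{With high probability} (w.h.p.)
means with probability tending to $1$. An $o(n)$ in the exponent of a random
estimate is understood in probability. We write $c$ for positive constants and $C$
for tight random constants. For instance, any finite measurable function evaluated
at a point of law $\mu$ is tight. This applies to inverse sizes and $C^r$ norms of
local invariant manifolds.

We write $H$ for entropy and $I$ for mutual information. A partition is identified
with the random atom containing a given random point. When no point is displayed,
it is a point $x$ of law $\mu$. For a real variable $Z$, let $[Z]_s$ be the dyadic
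interval of length $2^{-\lfloor s\rfloor}$ that contains it. We write $A\prec B$ if
$H(A\mid B)=o(n)$.

Two elementary facts will be used without comment. Let $|Z|\le2^{O(n)}$ and
$s=O(n)$.
\begin{itemize}
\item If two conditionally independent copies of $Z$ given $B$ are w.h.p.\ within
$2^{-s+o(n)}$ of each other, then $[Z]_s\prec B$, by Fano's inequality.
\item Multiplying $Z$ by a $B$-measurable factor $J$, with $|J|\le2^{O(n)}$ and
$|J|=2^{o(n)}$ w.h.p., changes $H([Z]_s\mid B)$ by $o(n)$.
\end{itemize}

\subsection{Normal forms}\label{nf}

We use the theorem of Kalinin and Sadovskaya \cite[Theorem 2.5 and Corollary
2.4]{KS}, applied to $f^{-1}$. There is a measurable family of smooth
diffeomorphisms $\cH_x:W^u(x)\to F_u(x)$, with $\cH_x(x)=0$,
$D\cH_x(x)=\mathrm{Id}$ and tempered local norms, with the following property. For
$y\in W^u(x)$ and $t\in\mathbb Z$, the map
$\cH_{f^ty}\circ f^t\circ\cH_x^{-1}$ is a polynomial whose $E_i$-component contains
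only monomials of degrees $s_j$ in the $E_j$-components with
$\sum_js_j\lambda_j\le\lambda_i$.

These polynomials have bounded degree. The $E_i$-component is the sum of a linear
function of the $E_i$-component and a polynomial in the slower components. It
follows that $\cH_x(W^k(y))=\cH_x(y)+F_k(x)$.

Let $\pi_k(x)$ be the Oseledets projection onto $E_k(x)$, and set
$\beta_x=\pi_k(x)\cH_x$ on $W^k(x)$. Then $\beta_{fx}\circ f=Df\circ\beta_x$, and
the level sets of $\beta_x$ are the leaves of $W^{k-1}$. A change of base point
changes $\beta_x$ by an affine map.

A function $\ell\ge1$ is \emph{tempered} if $\log\ell(f^jx)=o(|j|)$ almost surely.
The next lemma is proved in the appendix.

\begin{lemma}\label{reg}
The following hold for $x,x'$ in an invariant set of full measure, with some
$\alpha>0$.
\begin{enumerate}
\item[(a)] There is a tempered $\ell$ such that every Oseledets projection $\pi$
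satisfies $\|\pi(x)-\pi(x')\|\le\ell(x)\ell(x')d(x,x')^\alpha$.
\item[(b)] There is a finite measurable $C(\cdot)$ such that, for $y\in\xi^k(x)$
and $y'\in\xi^k(x')$,
\[
|\beta_x(y)-\beta_{x'}(y')|\le C(x)C(x')\big(d(x,x')+d(y,y')\big)^\alpha .
\]
\item[(c)] Let $W$ be $W^s$ or one of the $W^k$, and let $r\ge1$. There are a
$C^\infty$ diffeomorphism $\hat f$ of a closed manifold $\hat M$ and a measurable
map $\iota:M\to\hat M$ with $\iota f=\hat f\iota$, such that the point $x$ and the
$r$-jet of $W(x)$ at $x$ are locally smooth functions of $\iota(x)$. Moreover,
$d(\iota x,\iota x')\le\ell_r(x)\ell_r(x')d(x,x')^{\alpha_r}$, with $\ell_r$
tempered and $\alpha_r>0$.
\end{enumerate}
\end{lemma}

\subsection{Transverse measures}\label{trans}

Fix $k\ge2$ with $m_k=1$, and write $\lambda=\lambda_k$, $\gamma=\gamma_k$. An
\emph{affine coordinate} on $W^k(x)$ is a non-constant real affine function of
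$\beta_x$. Choose a measurable function $X=X^k:M\to[0,1]$ which, on each atom of
$\xi^k$, is an affine coordinate with infimum $0$ and supremum $1$. The pair
$(\xi_t^k,X)$ generates $\xi_t^{k-1}$.

Put $\psi(x)=-\log\diam X(\xi^k_1(x))\ge0$. On $\xi_t^k(x)$, the function
$X\circ f^t$ is an affine function of $X$, so
\[
\diam X(\xi^k_t(x))=2^{-S_t\psi(x)},\qquad S_t\psi=\sum_{i<t}\psi\circ f^i .
\]
The sum $S_t\psi$ differs from $\log\|Df^t|_{E_k}\|$ by a tight quantity. Since
$\psi\ge0$, the ergodic theorem gives $\int\psi\,d\mu=\lambda$.

The next lemma is a form of the transverse dimension formula of \cite{LY2}; see
also \cite{FH}. Let $\nu_x=X_*\mu_x^k$.

\begin{lemma}\label{dim}
The functions $i_s(x)=-\log\nu_x([X(x)]_s)$ satisfy $i_s/s\to\gamma$ in $L^1(\mu)$.
Consequently, for $s=O(n)$ and $0\le\lambda t\le s$,
\begin{equation}\label{prof}
H([X]_s\mid\xi^k_t)=\gamma(s-\lambda t)+o(n).
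\end{equation}
\end{lemma}

\begin{proof}
Let $t=\lceil(1+\eps)s/\lambda\rceil$ and $A=\xi_t(x)$, and let $B$ be the event
that $X\in[X(x)]_s$. With probability tending to $1$, the atom $\xi^k_t(x)$ meets
at most two cells of $[X]_s$, and so $\mu_x^k(A\cap B)\ge2^{-\eps s}\mu_x^k(A)$.
Since $\xi^{k-1}$ determines $B$, the ratio $\mu_x^k(A\mid B)/\mu_x^{k-1}(A)$ has
expectation at most $1$. Hence, with probability tending to $1$,
\[
\mu_x^k(B)=\frac{\mu_x^k(A\cap B)}{\mu_x^k(A\mid B)}
\ge2^{-2\eps s}\,\frac{\mu_x^k(A)}{\mu_x^{k-1}(A)} .
\]
By the ergodic theorem, $-t^{-1}\log\mu_x^j(\xi_t(x))\to h^j$. Thus
$(i_s/s-\gamma)^+\to0$ in probability. The family $i_s/s$ is uniformly integrable,
because there are at most $2^s+1$ cells.

It remains to bound the mean from below. For $t=\lfloor(1-\eps)s/\lambda\rfloor$,
\[
H([X]_s\mid\xi^k)\ge th^k-\sum_{i<t}H(\xi_{i+1}\mid\xi_i^k,[X]_s).
\]
After applying $f^i$, the $i$-th term is the entropy of $\xi_1$ given $\xi^k$ and a
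partition of the values of $X$ into intervals. The mesh of this partition is at
most $2^{1-s+S_t\psi}$, which tends to $0$ in probability. On a fixed atom of
$\xi^k$, this conditional entropy tends to the entropy given $X$ as the mesh tends
to $0$. By dominated convergence, each term is at most $h^{k-1}+o(1)$, uniformly in
$i$. Hence $\liminf\E i_s/s\ge(1-\eps)\gamma$, and the first claim follows.

Formula \eqref{prof} follows by invariance, since $S_t\psi=\lambda t+o(n)$.
\end{proof}

Let $e_{j,m}(x)$ be $1/m$ times the entropy of $[X]_{j+m}$ under $\nu_x$
conditioned on the cell $[X(x)]_j$.

\begin{lemma}\label{unif}
$\displaystyle\lim_{m\to\infty}\limsup_{b\to\infty}\frac1b\sum_{j=1}^{b}
\E|e_{j,m}-\gamma|=0$.
\end{lemma}

\begin{proof}
By \eqref{prof} and telescoping, the average of $\E e_{j,m}$ tends to $\gamma$. So
it suffices to bound the average of $\E(\gamma-e_{j,m})^+$.

Let $T_j=\min\{t:S_t\psi\ge j\}$. The sets $\xi^k_{T_j(x)}(x)$ form a partition that
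refines $\xi^k$. Let $g_{j,m}(x)$ be $-1/m$ times the logarithm of the probability
of the cell $[X(x)]_{j+m}$, conditioned on this atom and on $[X(x)]_j$. By
concavity of entropy, $e_{j,m}\ge\E(g_{j,m}\mid\xi^k,[X]_j)$. Therefore
$\E(\gamma-e_{j,m})^+\le\E(\gamma-g_{j,m})^+$.

Fix $\eps>0$. Let $G_m$ be the set of $y$ such that the interval of radius
$2^{-(1-\eps)m}$ about $X(y)$ has $\nu_y$-measure at most $2^{-(\gamma-2\eps)m}$.
The ratio between the mass of three adjacent cells and that of the middle cell has
mean at most $3$. So Lemma \ref{dim} gives $\mu(G_m)\to1$. Put
$B_m=\{\psi>\eps m\}\cup f^{-1}(M\setminus G_m)$.

Suppose that $f^{T_j-1}x\notin B_m$. Applying $f^{T_j}$, we see that the cell
$[X(x)]_{j+m}$ has probability at most $2^{-(\gamma-2\eps)m}$ in the atom. The atom
meets at most two cells of $[X]_j$. So, outside an event of probability
$2^{1-\eps m}$, the cell $[X(x)]_j$ has probability at least $2^{-\eps m}$ in it.
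In that case $g_{j,m}(x)\ge\gamma-3\eps$.

Finally, a given $t$ equals $T_j$ for at most $\psi(f^{t-1}x)+1$ values of $j$. By
the ergodic theorem, the indices $j$ with $f^{T_j-1}x\in B_m$ have upper density at
most $\lambda^{-1}\int_{B_m}(\psi+1)\,d\mu$. This tends to $0$ as $m\to\infty$.
\end{proof}

\section{Rigidity of partial entropy}\label{rig}

We keep the notation of Section \ref{trans} and assume that $\gamma=\gamma_k<1$.

\subsection{Entropy of sums}

For a probability measure $\sigma$, let $H_m(\sigma)$ be $1/m$ times its entropy on
dyadic intervals of length $2^{-m}$. A level-$i$ \emph{component} $\sigma^{(i)}$ is
the normalized restriction of $\sigma$ to a $\sigma$-random dyadic interval of
length $2^{-i}$, rescaled to $[0,1]$.

\begin{theorem}[{Hochman \cite[Theorem 2.7]{Ho}}]\label{hoch}
For every $\eps>0$ and $m$ there is $\delta>0$ such that the following holds for all
large $L$. Let $\sigma,\tau$ be probability measures on $[0,1]$ with
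$H_L(\sigma*\tau)<H_L(\sigma)+\delta$. Then there are disjoint sets
$I_1,I_2\subset\{1,\dots,L\}$ with $|I_1\cup I_2|>(1-\eps)L$ such that
\begin{itemize}
\item for $i\in I_1$, $H_m(\sigma^{(i)})>1-\eps$ with probability greater than
$1-\eps$;
\item for $i\in I_2$, $H_m(\tau^{(i)})<\eps$ with probability greater than $1-\eps$.
\end{itemize}
\end{theorem}

Suppose in addition that $\eps<(1-\gamma)/4$ and
\begin{equation}\label{por}
\frac1L\sum_{i=1}^L\E|H_m(\sigma^{(i)})-\gamma|\le\eps .
\end{equation}
Then $|I_1|\le2\eps L/(1-\gamma)$. Since $H_L(\tau)$ is the average of
$\E H_m(\tau^{(i)})$ up to $O(m/L)$, we obtain $H_L(\tau)=O_\gamma(\eps)$.

\begin{proposition}\label{sum}
Let $x$ have law $\mu$, and write $X=X(x)$. Let $Y$ be a real random variable, and
let $\cC$ be a random variable that determines $\xi^k(x)$. Let $0\le a<b=O(n)$ be
integers with $b-a\ge cn$. Assume that
\begin{align}
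H([X]_b\mid\cC,[Y]_b,[X]_a)&\ge\gamma(b-a)-o(n),\label{s1}\\
H([X+Y]_b\mid\cC,[X+Y]_a)&\le\gamma(b-a)+o(n).\label{s2}
\end{align}
Then $H([Y]_b\mid\cC,[Y]_a,[X]_b)=o(n)$.
\end{proposition}

\begin{proof}
Fix a small $\eps>0$. By Lemma \ref{unif}, choose $m$ such that the average of
$\E|e_{j,m}-\gamma|$ over $a\le j\le b$ is less than $\eps^2$ for large $n$. Take
$\delta$ from Theorem \ref{hoch}, and then $L$ large. Choose $j$ uniformly in
$[a,b-L]$; expectations below include this choice. Put $\cE_j=(\cC,[X]_j,[Y]_j)$.
Let $\sigma$ be the law of $X$ given $(\xi^k(x),[X]_j)$, and let $\tau$ be the law
of $Y$ given $\cE_j$. Rescale both to $[0,1]$.

By \eqref{s1} and \eqref{prof}, $I([X]_b;\cC,[Y]_b\mid\xi^k,[X]_a)=o(n)$. The chain
rule gives
\[
\E\,I([X]_{j+L};\cC,[Y]_{j+L}\mid\xi^k,[X]_j)\to0 .
\]
The left side is the mean relative entropy of the law of $([X]_{j+L},[Y]_{j+L})$
given $\cE_j$ with respect to the discretization of $\sigma\otimes\tau$. Both laws
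live on $4^L$ points. By Pinsker's inequality and the continuity of entropy,
\begin{align*}
L\,\E H_L(\sigma*\tau)&\le\E H([X+Y]_{j+L}\mid\cE_j)+O(1)\\
&\le\E H([X+Y]_{j+L}\mid\cC,[X+Y]_j)+O(1)\ \le\ \gamma L+O(1)
\end{align*}
for large $n$, with absolute constants. The last step is \eqref{s2} and
telescoping.

On the other hand, $\E H_L(\sigma)\to\gamma$, and
$H_L(\sigma*\tau)\ge H_L(\sigma)-O(1/L)$ always. By Markov's inequality, the
hypothesis of Theorem \ref{hoch} fails with probability $O(1/(\delta L))\le\eps$.
By the choice of $m$, \eqref{por} fails with probability $O(\eps)$. Hence
$\E H_L(\tau)=O_\gamma(\eps)$.

Since $H([Y]_{j+L}\mid\cC,[Y]_j,[X]_b)\le H([Y]_{j+L}\mid\cE_j)$, summing over $j$
bounds the desired entropy by $O_\gamma(\eps)(b-a)+O(L)$. Let $\eps\to0$.
\end{proof}

\subsection{Comparison of two leaves}

The following proposition is the core of the proof.

\begin{proposition}\label{key}
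Let $T=K_0n$, where $K_0\ge2$ is a fixed integer. Let $(x,z)$ be random points,
each of law $\mu$, such that
\begin{enumerate}
\item[(i)] w.h.p.\ $d(f^jx,f^jz)\le2^{-cn}$ for all $0\le j\le T$;
\item[(ii)] $I(\xi^k(z);x\mid\xi^k(x))=o(n)$.
\end{enumerate}
Then $\cD=(\xi^k_n(z),[X(z)]_{\lambda T})$ satisfies
$I(\cD;x\mid\xi_n^{k-1}(x))=o(n)$.
\end{proposition}

\begin{proof}
For $n\le t\le T$, put $\cG_t=(\xi_t^k(x),\xi_t^k(z))$.

\emph{Step 1: the two itineraries carry the same information.} Given $\eps>0$,
choose a finite partition $\cQ$ with null boundaries such that
$H(\xi_1\mid\xi\vee\cQ)<\eps$. For $i<t$,
\[
H(\xi_{i+1}(z)\mid\xi_i(z),\xi_t(x))
\le\eps+H(\cQ(f^iz)\mid\cQ(f^ix))+H(\cQ\mid\xi_{t-i}).
\]
The middle term tends to $0$ uniformly in $i$, by (i). The last term tends to $0$
as $t-i\to\infty$. Summing over $i$ gives $\xi^k_t(z)\prec(\xi^k(z),\xi^k_t(x))$.
Together with (ii), this yields
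\begin{equation}\label{ind}
I(\cG_t;x\mid\xi_t^k(x))=o(n).
\end{equation}

\emph{Step 2: the two coordinates are almost proportional.} Let $e\in E_k(x)$ and
$e'\in E_k(z)$ be unit vectors with $\langle e,e'\rangle\ge0$. By (i) and Lemma
\ref{reg}(a), the lines $E_k(f^jx)$ and $E_k(f^jz)$ are w.h.p.\ $2^{-cn}$-close for
all $j\le T$. By induction on $j$, so are the unit vectors along $Df^je$ and
$Df^je'$. Multiplying the one-step expansion rates gives
$|Df^te|/|Df^te'|=1+O(2^{-cn})$.

Let $(y,w)$ be a conditionally independent copy of $(x,z)$ given $\cG_t$. It also
satisfies (i). Write $\beta_x(y)=pe$ and $\beta_z(w)=p'e'$. Lemma \ref{reg}(b) at
time $t$ shows that the vectors $p\,Df^te$ and $p'Df^te'$ are w.h.p.\
$2^{-cn}$-close. Their lengths are tight, and $|Df^te|=2^{\lambda t+o(n)}$. Hence,
w.h.p.,
\begin{equation}\label{pp}
|p-p'|\le2^{-\lambda t-cn},\qquad |p'|\le2^{-\lambda t+o(n)} .
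\end{equation}
As $X$ is an affine coordinate, $X(y)-X(x)=p\,d_xX(e)$ and
$X(w)-X(z)=p'd_zX(e')$.

Put $J=d_xX(e)/d_zX(e')$. Both $|J|$ and $1/|J|$ are tight. Atoms of $\xi_n^k$ are
exponentially small, $X$ is smooth along leaves, and $E_k$ satisfies Lemma
\ref{reg}(a). So two conditionally independent copies of $J$ given $\cG_n$ are
w.h.p.\ $2^{-cn}$-close. Thus there is a $\cG_n$-measurable $J_0$, with
$2^{-n}\le|J_0|\le2^n$, such that $|J-J_0|\le2^{-cn}$ w.h.p. Define
\[
Y=J_0X(z)-X(x).
\]
By \eqref{pp}, two conditionally independent copies of $Y$ given $\cG_t$ are
w.h.p.\ within $2^{-\lambda t-c_1n}$ of each other, for some $c_1>0$ independent of
$t$. Therefore
\begin{equation}\label{lead}
[Y]_{\lambda t+c_1n}\prec\cG_t .
\end{equation}

\emph{Step 3: windows of scales.} Divide $[n,T]$ into a bounded number of intervals
$[t,t']$ of nearly equal length, with $\lambda(t'-t)\le c_1n$. For one of them, we
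apply Proposition \ref{sum} with $a=\lfloor\lambda t\rfloor$,
$b=\lfloor\lambda t'\rfloor$, $\cC=\cG_n$ and $X=X(x)$. By \eqref{lead},
$(\cC,[Y]_b,[X]_a)\prec\cG_t$. So, up to $o(n)$, the left side of \eqref{s1} is at
least $H([X]_b\mid\cG_t)$. This equals $\gamma(b-a)+o(n)$, by \eqref{ind} and
\eqref{prof}. Since $X+Y=J_0X(z)$, the left side of \eqref{s2} is at most
\[
H([X(z)]_b\mid\xi^k(z),[X(z)]_a)+o(n)=\gamma(b-a)+o(n).
\]
Thus $H([Y]_b\mid\cG_n,[Y]_a,X(x))=o(n)$.

We sum over the windows and use \eqref{lead} with $t=n$. This gives
$[Y]_{\lambda T}\prec(\cG_n,X(x))$, and hence
\[
[X(z)]_{\lambda T}\prec(\xi_n^{k-1}(x),\xi_n^k(z)).
\]
By \eqref{ind}, $I(\xi^k_n(z);x\mid\xi_n^{k-1}(x))=o(n)$. The proposition follows.
\end{proof}

\subsection{From zero information to vanishing}

Write $\zeta=\xi^{k-1}$ and $\zeta_t=\xi_t^{k-1}$.

\begin{lemma}\label{comp}
Let $\Phi:M\to\R^q$ be a fixed measurable map. Let $x$ have law $\mu$, and assume
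that $I(\cD;x\mid\zeta_n(x))=o(n)$. Let $t$ be uniform in $\{n,\dots,2n\}$ and
independent of $(x,\cD)$. Let $P$ be a random linear form on $\R^q$ which is
conditionally independent of $x$ given $(t,\cD,\zeta_t(x))$. Let $y$ be drawn
independently from the conditional measure on $\zeta_t(x)$.

If $|P\Phi(f^tx)|\le\eps_n$ w.h.p., then $P\Phi(f^ty)/\eps_n$ is tight.
\end{lemma}

\begin{proof}
For an atom $A$ of $\zeta$, let $m_A$ be the image under $\Phi$ of its conditional
measure, and let $V_A$ be the linear span of the support of $m_A$. By compactness,
there is $\rho(A)>0$ such that, for $\rho\le\rho(A)$, every linear form $Q$ of norm
$1$ on $V_A$ satisfies
\[
m_A\{v:|v|<1/\rho,\ |Qv|>2\rho\}>2\rho .
\]
Fix $\rho>0$. Divide the ball of radius $1/\rho$ into finitely many cells of
diameter less than $\rho$, and add its complement. Let $\cQ$ be the pullback of this
partition by $\Phi$. For every $m$, the chain rule gives
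\[
\frac1{n+1}\sum_{t=n}^{2n}I(\cQ(f^tx);\cD\mid\zeta_t)
\le\frac mn\,I(x;\cD\mid\zeta_n)+H(\cQ\mid\zeta_m).
\]
So the left side tends to $0$.

Put $A=\zeta(f^tx)$. By Pinsker's inequality, w.h.p.\ the law of the cell of
$\Phi(f^tx)$ given $(t,\cD,\zeta_t(x),P)$ is within $\rho$, in total variation, of
its law under $m_A$. If also $\rho(A)\ge\rho$, then
$|P\Phi(f^tx)|\ge\rho\,\|P|_{V_A}\|$ with conditional probability greater than
$\rho$. Hence $\|P|_{V_A}\|\le\eps_n/\rho$, outside an event of probability
$\mathbb P(\rho(A)<\rho)+o(1)$. The law of $A$ does not depend on $n$, so
$\|P|_{V_A}\|/\eps_n$ is tight. Finally, $\Phi(f^ty)$ is tight and lies in $V_A$.
\end{proof}

\subsection{The intermediate directions}

\begin{proof}[Proof of Theorem \ref{mid}]
Assume that $\gamma_k<1$. Let $T=K_0n$ and $N=T+n$, with $K_0$ large. Draw $z$ from
the conditional measure on $\xi_N^{k+1}(x)$.

\emph{Step 1: the coupling.} Backward contraction from time $N$ gives hypothesis
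(i) of Proposition \ref{key}. For (ii), the points $x$ and $z$ are conditionally
independent given $\xi_N^{k+1}$, so
\[
I(\xi^k(z);x\mid\xi^{k+1})\le I(\xi^k(z);\xi_N\mid\xi^{k+1})=N(h^{k+1}-h^k).
\]
The values $X^{k+1}(x)$ and $X^{k+1}(z)$ differ by at most
$2^{-\lambda_{k+1}N+o(n)}$. So Lemma \ref{dim} at level $k+1$ gives
\[
I(\xi^k(z);\xi^k(x)\mid\xi^{k+1})\ge\gamma_{k+1}\lambda_{k+1}N-o(n).
\]
Subtracting and using \eqref{LY} proves (ii). Let $\cD$ be as in Proposition
\ref{key}.

\emph{Step 2: $\cD$ reveals the slow direction.} Choose measurably a typical point
$o$ in each atom of $\xi^{k+1}$. Let $q$ and $v$ be the $E_k$- and
$E_{k+1}$-components of $\cH_o$, viewed as real functions. On $W^{k+1}(o)$, the
fibers of $(q,v)$ are the leaves of $W^{k-1}$. The fibers of $v$ are the leaves of
$W^k$, and $q$ is an affine coordinate on each of them. Put
\[
a(y)=dq(e)/dv(e),\qquad 0\ne e\in E_{k+1}(y).
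\]
We must show that $a$ is almost surely constant on the atoms of $\zeta$.

Let $w_j$ be the orthogonal projection of $f^jz-f^jx$ to $T_{f^jx}M$. W.h.p.,
$d(f^jx,f^jz)\le2^{-(N-j)\lambda_{k+1}+o(n)}$ for $0\le j\le N$. Moreover,
\[
w_j=Df^{-1}w_{j+1}+O\big(d(f^{j+1}x,f^{j+1}z)^2\big).
\]
Project this recursion to $F_k$ and sum. The $F_k$-component of $w_0$ is then at
most $2^{-(\lambda_{k+1}+\kappa)N+o(n)}$, where
$\kappa=\min\{\lambda_k-\lambda_{k+1},\lambda_{k+1}\}$. By Taylor's formula on
$W^{k+1}(x)$,
\[
q(z)-q(x)=a(x)\big(v(z)-v(x)\big)+O\big(2^{-(\lambda_{k+1}+\kappa)N+o(n)}\big).
\]
Since $\gamma_{k+1}>0$, the transverse measures at level $k+1$ have no atoms, by
Lemma \ref{dim}. Pulling back from time $N$ gives
$|v(z)-v(x)|=2^{-\lambda_{k+1}N+o(n)}$ w.h.p.

Now $\zeta(x)$ determines $q(x)$ and $v(x)$, while $\cD$ determines $v(z)$ exactly
and $q(z)$ up to $2^{-\lambda_kT+o(n)}$. So there is a function $\bar a$ of
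$(\cD,\zeta(x))$ such that, w.h.p.,
\[
|a(x)-\bar a|\le2^{-\kappa N+\lambda_kn+o(n)} .
\]

\emph{Step 3: conclusion.} Let $t$ and $y$ be as in Lemma \ref{comp}. In the
coordinates $(q,v)$, the map $f^t$ has the form $(A_1q+p(v),A_2v+b)$. So on
$\zeta_t(x)$ we have $a\circ f^t=Aa+B$, where $A$ and $B$ are constant on this atom
and $|A|=2^{t(\lambda_k-\lambda_{k+1})+o(n)}$. Take $\Phi=(1,a)$, and let $P$ be the
form with $P\Phi=a-A\bar a-B$. If $K_0$ is large, then $|P\Phi(f^tx)|\le2^{-n}$
w.h.p. By Lemma \ref{comp}, $a(f^ty)-a(f^tx)\to0$ in probability.

The pair $(f^tx,f^ty)$ consists of two independent samples from a random atom of
$\zeta$, and its law does not depend on $n$. Hence the difference vanishes almost
surely.
\end{proof}

\subsection{The weakest direction}

\begin{proof}[Proof of Theorem \ref{top}]
Take $k=u$, assume that $\gamma_u<1$, and write $h=h_\mu(f)$. Fix $K>0$, and let
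$x,x',t,y$ be as in Definition \ref{def}(2). We shall choose a jet order $r$, a
degree $R$, and integers $T=K_0n$ and $N=K_1n$, in this order. We take
$\lambda K_0>K+2$.

\emph{Step 1: the coupling.} Since $\mu$ is hyperbolic, the partitions adapted to
Lyapunov charts of \cite[Section 2.4]{LY1} (see also \cite{BPS}) provide a countable
partition $\cP$ of finite entropy and $c_0>0$ with the following property. Writing
$\cP_a^b=\bigvee_{i=a}^bf^{-i}\cP$, we have $\diam\cP_{-N}^N(x)\le2^{-c_0N}$ for
almost every $x$ and all large $N$. In particular $\cP$ is generating, and
\begin{equation}\label{words}
H(\cP_1^N\mid\xi)=Nh+o(N),\qquad H(\cP_{-N}^0\mid\xi)=o(N).
\end{equation}
Indeed, the first estimate holds because
\[
H(\xi_N\mid\xi\vee\cP_1^N)=\sum_{i<N}H(\xi_1\mid\xi\vee\cP_{1-i}^{N-i})=o(N),
\]
and the second because $H(\cP\mid\xi_i)\to0$. The same estimates hold for $\eta$,
with time reversed.

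Draw $z$ from $\mu$ conditioned on $\cP_{-N}^N(x')$. Then
$d(x',z)\le2^{-c_0N}$ w.h.p. As $f^{-n}x'\in\eta(f^{-n}x)$, hypothesis (i) of
Proposition \ref{key} holds when $K_1$ is large.

To check (ii), let $U^-=\cP_{-N}^0(x')$ and $U^+=\cP_1^N(x')$. These are also the
words of $z$. The points $x$ and $x'$ are conditionally independent given
$f^n\eta$. So \eqref{words} for $\eta$ gives
\[
I(U^-;x)\le H(U^-)-H(U^-\mid f^n\eta)\le Nh-(N-n)h+o(n)=nh+o(n).
\]
The points $z$ and $x$ are conditionally independent given $(U^-,U^+)$. So
\eqref{words} gives
\[
I(\xi(z);x\mid U^-)\le I(\xi(z);U^+\mid U^-)
\le H(U^+)-H(U^+\mid\xi(z),U^-)=o(n).
\]
Thus $I(\xi(z);x)\le nh+o(n)$.

Now consider $U=\cP_{-n}^0(x')$, which has entropy $nh+o(n)$. By \eqref{words},
$U\prec\xi(z)$. By martingale convergence, the probability that
$\cP(f^{-i}x)\ne\cP(f^{-i}x')$ tends to $0$ as $n-i\to\infty$. Since
$H(\cP)<\infty$, this gives $U\prec\cP_{-n}^0(x)\prec\xi(x)$. Hence
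$I(\xi(z);\xi(x))\ge nh-o(n)$, and subtraction proves (ii). Let $\cD$ be as in
Proposition \ref{key}.

\emph{Step 2: the deviation.} Let $(x_0,z_0)$ be a conditionally independent copy
of $(x,z)$ given $(t,\cD,\zeta_t(x))$. Let $X'$ be the affine coordinate on
$W^u(z_0)$ that extends $X|_{\xi(z)}$. Let $\bar X$ be the left endpoint of
$[X(z)]_{\lambda T}$.

All the points $x,y,x',z,x_0,z_0$ have law $\mu$, and they are w.h.p.\
exponentially close to each other. By Lemma \ref{reg}(a), for $w\in\{x,y\}$ the
discs $W^s_\loc(w)$ and $W^u_\loc(z_0)$ meet w.h.p.\ at a point $w^*$ with
$d(w,w^*)\le2^{-c_2n}$, at an angle whose inverse is tight. Here $c_2>0$ does not
depend on $r$. Put
\[
\Delta(w)=X'(w^*)-\bar X .
\]
W.h.p.\ we have $x'\in W^s_\loc(x)$ and $z\in W^u_\loc(z_0)$. So transversality
gives $d(x^*,z)\le C2^{-c_0N}$. For large $K_1$, it follows that w.h.p.
\begin{equation}\label{dx}
|\Delta(x)|\le2^{-(K+1)n}.
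\end{equation}

\emph{Step 3: polynomial approximation.} Choose $r$ with $c_2r>K+2$, and apply
Lemma \ref{reg}(c) to $W^s$. Let $\hat\cH$ be the normal form coordinates of
$(\hat f,\iota_*\mu)$. By the H\"older estimate for $\iota$, typical points on one
unstable leaf of $f$ lift to one unstable leaf of $\hat f$.

Take a chart at $x_0$ adapted to $F_u\oplus E^s$. Each $\hat w\in\hat M$ near
$\iota x_0$ determines smoothly a polynomial graph $\Gamma(\hat w)$ of degree $r$
over $E^s$. For $\hat w=\iota w$, this graph is the Taylor approximation of $W^s(w)$
at $w$. Put
\[
G(\hat w)=X'\big(\Gamma(\hat w)\cap W^u_\loc(z_0)\big)-\bar X .
\]
By the implicit function theorem, w.h.p.\ $G$ is smooth near $\iota x_0$. The
inverse size of its domain and each of its $C^j$ norms are tight. For
$w\in\{x,y\}$, Taylor's formula along $W^s(w)$ gives
$|G(\iota w)-\Delta(w)|\le C2^{-c_2rn}$.

Choose measurably a typical point $o(A)$ in each atom $A$ of $\zeta$, and write
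$o=o(\zeta(f^tx))$. The points $\iota f^tw$ and $\iota f^tx_0$ are at tight leaf
distance from $\iota o$. Backward contraction gives
$|\hat\cH_{\iota x_0}(\iota w)|\le C2^{-\hat cn}$, with $\hat c>0$ depending on $r$.
Choose $R$ with $\hat cR>K+2$. Let $Q$ be the Taylor polynomial of degree $R$ of
$G\circ\hat\cH_{\iota x_0}^{-1}$ at $0$. Then w.h.p.
\begin{equation}\label{approx}
|\Delta(w)-Q(\hat\cH_{\iota x_0}(\iota w))|\le2^{-(K+1)n},\qquad w\in\{x,y\}.
\end{equation}

The map $\hat\cH_{\iota x_0}\circ\hat f^{-t}\circ\hat\cH_{\iota o}^{-1}$ is a
polynomial whose degree is bounded by some $\hat d$ independent of $t$. For
$w\in M$, let $\Phi(w)$ list the monomials of degree at most $R\hat d$ in the
coordinates of $\hat\cH_{\iota o(\zeta(w))}(\iota w)$. The coordinates are taken in
a measurable frame at the base point. The map $\Phi$ does not depend on $n$, and
\[
Q(\hat\cH_{\iota x_0}(\iota w))=P\Phi(f^tw)
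\]
for a linear form $P$ determined by $(t,\cD,\zeta_t(x),x_0,z_0)$.

\emph{Step 4: conclusion.} By \eqref{dx} and \eqref{approx}, Lemma \ref{comp}
applies with $\eps_n=2\cdot2^{-(K+1)n}$. Using \eqref{approx} again, we get w.h.p.
\[
|X'(y^*)-X'(z)|\le C2^{-(K+1)n}.
\]
The function $X'$ is a submersion whose fiber through $z$ is $W^{u-1}(z)$. So $y^*$
is within $C2^{-(K+1)n}$ of a point of $W^{u-1}_\loc(z)$ that is exponentially close
to $z$.

Finally, apply Lemma \ref{reg}(c) to $W^{u-1}$, with a large order $r'$. The
$r'$-jets of this lamination at $z$ and $x'$ differ by at most
$C2^{-\alpha_{r'}c_0N}$. So that point is within
$C(2^{-\alpha_{r'}c_0N}+2^{-cr'n})$ of $W^{u-1}_\loc(x')$, with $c$ independent of
$r'$ and of $K_1$. Choose $r'$, and then $K_1$, large. Since $y^*\in W^s_\loc(y)$,
we conclude that $\dist(W^s_\loc(y),W^{u-1}_\loc(x'))\le2^{-Kn}$ w.h.p.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
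Assume that $\mu$ is non-integrable. If $h_\mu(f)=0$ there is nothing to prove.
Otherwise, let $l$ be the least index with $h^l>0$. If $l<u$, Theorem \ref{top}
gives $\gamma_u=1$. Theorem \ref{mid} then gives
$\gamma_{u-1}=\dots=\gamma_{l+1}=1$ in turn. By \eqref{LY}, the bound \eqref{KY} is
an equality for $k\ge l$. For $k<l$ it is an equality because $h^k=0$.
\end{proof}

\section{Applications and examples}\label{app}

\subsection{Continuity of partial entropy}

\begin{proof}[Proof of Corollary \ref{cont}]
For large $n$, the measure $\mu_n$ has exactly $u$ positive exponents, all simple.
By \cite[Section 1.1]{CP}, the convergence of the maps, of the measures and of the
sum of the top $k$ exponents implies $\limsup h^k_{\mu_n}(f_n)\le h^k_\mu(f)$.

The bound \eqref{KY} holds for $\mu_n$, since \eqref{LY} is valid in class
$C^{1+\alpha}$ \cite{Br}. Its right side converges to that of $\mu$, which equals
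$h^k_\mu(f)$ by Theorem \ref{main}.
\end{proof}

\subsection{SRB measures and Gibbs $u$-states}

\begin{proof}[Proof of Corollary \ref{srb}]
By \cite{BPS}, $\dim_H\mu$ is the sum of the unstable and stable dimensions. The
first is $\dim F_u$, and $h_\mu(f)$ is the sum of the positive exponents. Apply
Theorem \ref{main} to $f^{-1}$. The stable transverse dimensions equal $1$ for the
negative exponents among $\chi_1,\dots,\chi_j$. The next one is
$(\chi_1+\dots+\chi_j)/|\chi_{j+1}|$, and the others vanish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gibbs}]
Absolute continuity along $W^{u-1}$ gives $h^{u-1}=\sum_{j<u}m_j\lambda_j$. If
$\gamma_u=1$, then Pesin's entropy formula holds, and $\mu$ is SRB by \cite{LY1}.
\end{proof}

\subsection{Horseshoes}\label{ex}

Let $g_1,\dots,g_m\in\mathrm{SL}(2,\R)$ have positive entries. Assume that they map
the closed positive cone to pairwise disjoint projective intervals, and that their
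inverses do the same to the closed complementary cone. Let
$V=\mathrm{Sym}^{u-1}\R^2$ be the space of binary forms of degree $u-1$.

For large $b$, consider an affine horseshoe in $V\times\R$ with $m$ full branches,
on which $Df=(b\,\mathrm{Sym}^{u-1}g_i,\,b^{-1})$. Extend it to a diffeomorphism of
a closed manifold. Take the horizontal and vertical plaques for $\xi$ and $\eta$.

\begin{proposition}
Every ergodic measure on this horseshoe is non-integrable, and so satisfies the
Kaplan--Yorke formula.
\end{proposition}

\begin{proof}
The cocycle $(g_i)$ has an unstable line $\R\ell_-$, which depends only on the past
itinerary, and a stable line $\R\ell_+$, which depends only on the future. Two
itineraries that first differ at position $j$ give lines at distance between
$2^{-O(j)}$ and $2^{-cj}$. The positive exponents are simple, and $E_j$ is spanned
by $e_j=\ell_-^{u-j}\ell_+^{j-1}$. In each horizontal plaque, the leaves of $W^j$
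are parallel to $F_j$.

Suppose that $h^{k-1}>0$, so that the measures $\mu_x^{k-1}$ have no atoms.

If $k<u$ and $x\ne y\in\xi^{k-1}(x)$, we can write
$\ell_+(y)=\ell_+(x)+\tau\ell_-$ with $\tau\ne0$. Then $E_{k+1}(y)$ is spanned by
$e_{k+1}+k\tau e_k$ modulo $F_{k-1}$. So $\mu$ is not integrable at level $k$.

If $k=u$, let $\phi\in V$ be the horizontal displacement from $f^tx$ to $f^ty$. It
is almost surely non-zero, and its law does not depend on $n$. The distance in
Definition \ref{def}(2) is at least $2^{-O(n)}\dist(\phi,F_{u-1}(f^tx'))$. The space
$F_{u-1}$ consists of the forms divisible by $\ell_-$. So the last distance is
comparable to $|\phi|$ evaluated at the unit zero of $\ell_-(f^tx')$.

As $h_\mu(f)>0$, the itineraries of $x$ and $x'$ differ w.h.p.\ at some time in
$[-2n,-n]$. Hence the lines spanned by $\ell_-(f^tx')$ and $\ell_-(f^tx)$ are at
distance between $2^{-O(n)}$ and $2^{-cn}$. The zeros of $\phi$ are isolated and
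have order at most $u-1$. So the distance is w.h.p.\ at least $2^{-O(n)}$, and $\mu$
is not integrable at level $u$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{reg}}

(a) This is the H\"older continuity of Oseledets subspaces; see
\cite[Section 5.3]{BP} and \cite{ABF}. Brin's argument applies to the slow
filtrations of $f$ and of $f^{-1}$. The exponent depends only on $f$ and the
Lyapunov spectrum. The constant is a power of the Oseledets regularity constant for
a fixed small $\eps$, and is therefore tempered. The projections are obtained from
the two filtrations, whose angles are tempered.

(b) For every $j$, we have
$\beta_x(y)=\pi_k(x)Df^j\cH_{f^{-j}x}(f^{-j}y)$. Let $w_j$ be the orthogonal
projection of $f^{-j}y-f^{-j}x$ to $T_{f^{-j}x}M$. Replacing
$\cH_{f^{-j}x}(f^{-j}y)$ by $w_j$ causes an error $2^{-2j\lambda_k+o(j)}$, and
$\|\pi_k(x)Df^j\|=2^{j\lambda_k+o(j)}$. Hence, uniformly for $y\in\xi^k(x)$,
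\[
|\beta_x(y)-\pi_k(x)Df^jw_j|\le C(x)2^{-j\lambda_k/2}.
\]
The vector $Df^jw_j$ is a $2^{O(j)}$-Lipschitz function of $(x,y)$, and $\pi_k$
satisfies (a). Put $\delta=d(x,x')+d(y,y')$. Taking $j$ to be a small multiple of
$|\log\delta|$ proves (b), with a smaller $\alpha$.

(c) Replacing $f$ by $f^{-1}$ if necessary, we may assume that $W$ is a strong
unstable lamination. Let $M_0=M$, and let $M_{i+1}$ be the Grassmann bundle of
$(\dim W)$-planes in $TM_i$. The map $f$ induces $C^\infty$ diffeomorphisms $f_i$ of
these closed manifolds. A submanifold of $M_i$ of dimension $\dim W$ lifts to
$M_{i+1}$ by its tangent planes. Let $\iota_i(x)$ be the point over $x$ of the
$i$-th lift of $W(x)$. Take $\hat M=M_r$, $\hat f=f_r$ and $\iota=\iota_r$. In the
induced charts, the partial derivatives of order at most $r$ of a graph are among
the coordinates of its $r$-th lift. This gives the claim about jets.

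Suppose that the $i$-th lift of $W$ is a strong unstable lamination of
$(f_i,(\iota_i)_*\mu)$. Then $\iota_{i+1}$ is a fast Oseledets bundle, so (a) on
$M_i$ and induction give its H\"older estimate. The new exponents on $M_{i+1}$ are
differences between an exponent transverse to the lamination and an exponent along
it, so they are negative. The lifted leaves contract backwards at the same rates as
before, because local leaves have tempered $C^2$ norms. Thus the next lift is again
a strong unstable lamination, which completes the induction. \qed

\begin{thebibliography}{99}
\footnotesize
\bibitem{ALOS} S. Alvarez, M. Leguil, D. Obata and B. Santiago, Rigidity of
$U$-Gibbs measures near conservative Anosov diffeomorphisms on $\mathbb T^3$,
arXiv:2208.00126.
\bibitem{ABF} V. Ara\'ujo, A. Bufetov and S. Filip, On H\"older-continuity of
Oseledets subspaces, J. Lond. Math. Soc. 93 (2016).
\bibitem{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport, Hausdorff dimension of
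planar self-affine sets and measures, Invent. Math. 216 (2019).
\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge
Univ. Press, 2007.
\bibitem{BPS} L. Barreira, Ya. Pesin and J. Schmeling, Dimension and product
structure of hyperbolic measures, Ann. of Math. 149 (1999).
\bibitem{Br} A. Brown, Smoothness of stable holonomies inside center-stable
manifolds, Ergodic Theory Dynam. Systems 42 (2022).
\bibitem{BEFR} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, Measure
rigidity for generalized u-Gibbs states and stationary measures via the
factorization method, arXiv:2502.14042.
\bibitem{BRH} A. Brown and F. Rodriguez Hertz, Measure rigidity for random dynamics
on surfaces and related skew products, J. Amer. Math. Soc. 30 (2017).
\bibitem{CP} \emph{Continuity properties of partial entropy}, arXiv:2605.13273.
\bibitem{EM} A. Eskin and M. Mirzakhani, Invariant and stationary measures for the
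$\mathrm{SL}(2,\R)$ action on moduli space, Publ. Math. IH\'ES 127 (2018).
\bibitem{EPZ} A. Eskin, R. Potrie and Z. Zhang, Geometric properties of partially
hyperbolic measures and applications to measure rigidity, arXiv:2302.12981.
\bibitem{FH} D.-J. Feng and H. Hu, Dimension theory of iterated function systems,
Comm. Pure Appl. Math. 62 (2009).
\bibitem{FKYY} P. Frederickson, J. Kaplan, E. Yorke and J. Yorke, The Liapunov
dimension of strange attractors, J. Differential Equations 49 (1983).
\bibitem{Ho} M. Hochman, On self-similar sets with overlaps and inverse theorems
for entropy, Ann. of Math. 180 (2014).
\bibitem{HR} M. Hochman and A. Rapaport, Hausdorff dimension of planar self-affine
sets and measures with overlaps, J. Eur. Math. Soc. 24 (2022).
\bibitem{KS} B. Kalinin and V. Sadovskaya, Normal forms for non-uniform
contractions, J. Mod. Dyn. 11 (2017); arXiv:1604.03963.
\bibitem{Ka} A. Katz, Measure rigidity of Anosov flows via the factorization
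method, Geom. Funct. Anal. 33 (2023).
\bibitem{LS} F. Ledrappier and J.-M. Strelcyn, A proof of the estimation from below
in Pesin's entropy formula, Ergodic Theory Dynam. Systems 2 (1982).
\bibitem{LY1} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms.
Part I, Ann. of Math. 122 (1985).
\bibitem{LY2} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms.
Part II, Ann. of Math. 122 (1985).
\bibitem{LY3} F. Ledrappier and L.-S. Young, Dimension formula for random
transformations, Comm. Math. Phys. 117 (1988).
\bibitem{LPZ} J. Li, W. Pan and Z. Zhang, Dimension of affine iterated function
systems on $\R^d$, arXiv:2610.15485.
\bibitem{Ra} A. Rapaport, On self-affine measures associated to strongly
irreducible and proximal systems, Adv. Math. 449 (2024).
\bibitem{Wu} M. Wu, Projection theorems with countably many exceptions and
applications to the exact overlaps conjecture, preprint, 2025.
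\end{thebibliography}

\end{document}
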